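\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\PI}{{\rm PI}\text{-}{\rm deg}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\wt}{wt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
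\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Elliptic Algebras and Deformations of Quantum Affine Spaces at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the centre and the PI degree of algebras that degenerate to a quantum affine space, or more generally to a quantum toric algebra, at roots of unity. We show that the obstruction to lifting the centre is a bivector whose weights are severely restricted. This gives a combinatorial condition under which every filtered deformation is a finite module over its centre and has the same PI degree as its associated graded algebra. No presentation as an iterated Ore extension is needed.

Our main application is to the elliptic algebras $Q_{n,k}(E,\tau)$ of Feigin and Odesskii, for arbitrary coprime $n$ and $k$. For $\tau$ of finite order, with $n\tau$ of order at least $3$, and for $E$ outside a discrete set of curves, we prove that $Q_{n,k}(E,\tau)$ is a noetherian regular domain that is finite over its centre. We compute its PI degree and describe its centre. We deduce that, for very general $(E,\tau)$, the centre is a polynomial ring in $\gcd(n,k+1)$ variables.
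\end{abstract}

\section{Introduction}

The PI degree of a prime affine PI algebra bounds the dimensions of its irreducible representations, and it is the first invariant one needs in order to study its Azumaya locus or its discriminant. For quantum algebras at roots of unity it is usually found in two steps. One first replaces the algebra by a quantum affine space. One then reads off the answer from the invariant factors of a skew-symmetric integral matrix, following De Concini and Procesi \cite{DP}. This is how Bell, Launois and Rogers \cite{BLR} treat partition subalgebras, quantum Schubert varieties and quantum Grassmannians. Their first step rests on a theorem of Haynal \cite{Hay}, which applies to iterated Ore extensions with suitable skew derivations. Many algebras degenerate to a quantum affine space without being of this form, and for some of them it is not even known whether they are PI. Our aim is to carry out the first step using only the degeneration.

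Let $\K$ be a field, $\Lambda$ a lattice, and $\Gamma$ the set of lattice points in a rational polyhedral cone of full dimension. Let $\V\subseteq\Hom(\Lambda,\Z)$ be the set of primitive inner normals to the facets of this cone. A \emph{quantum toric algebra} is an algebra $B=\bigoplus_{\alpha\in\Gamma}\K x^\alpha$ with $x^\alpha x^\beta\in\K^*x^{\alpha+\beta}$. Quantum affine spaces are the case $\Gamma=\N^n$. We write $x^\alpha x^\beta=\chi(\alpha,\beta)x^\beta x^\alpha$, we assume that the values of the bicharacter $\chi$ are roots of unity, and we denote its radical by $\Lambda_0\subseteq\Lambda$. We grade $B$ by a homomorphism $\deg:\Lambda\to\Z$ that is nonnegative on $\Gamma$.

Call $\gamma\in\Lambda_0$ \emph{critical} if $v(\gamma)\geq-1$ for all $v\in\V$, and the $v\in\V$ with $v(\gamma)=-1$ span a subspace of $\Hom(\Lambda,\K)$ of dimension at most $2$. Our first result is the following.

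\begin{maintheorem}\label{mainA}
Let $A$ be an $\N$-filtered $\K$-algebra with $\gr A\cong B$. Assume that one of the following holds:
\begin{enumerate}[(a)]
\item there is no critical element of negative degree;
\item $\mathrm{char}(\K)=0$ and $A$ is a PI algebra.
\end{enumerate}
Then $\gr Z(A)=Z(B)$, the algebra $A$ is a finite module over $Z(A)$, and
$$\PI(A)=\PI(B)=[\Lambda:\Lambda_0]^{1/2}.$$
\end{maintheorem}

Condition (a) does not involve the lower order terms in the relations of $A$. It holds for every cone if $\chi=q^M$, where the integral form $M$ is nondegenerate and the order of $q$ does not divide the largest invariant factor of $M$. The Weyl algebra in characteristic $0$ shows that some condition is necessary. Etingof \cite{Eti} asked whether a filtered deformation of an affine commutative domain in positive characteristic is always PI, and Bell \cite{Bel} proved that this is so in dimension two. Theorem \ref{mainA} answers the analogous question for quantum toric algebras satisfying (a), in all dimensions and characteristics. It does not settle the commutative case.

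We now turn to our main application. Let $n>k\geq1$ be coprime integers, let $\eta$ be a point of the upper half-plane $\HH$, and let $\tau$ be a point of $E=\C/(\Z+\Z\eta)$. Feigin and Odesskii \cite{OF89} attached to these data a quadratic algebra $Q_{n,k}(E,\tau)$ on $n$ generators, whose definition is recalled in Section \ref{sectionElliptic}. Here the points $\tau$ of finite order play the role of roots of unity. For $k=n-1$ the algebra is a polynomial ring, and we exclude this case. For $k=1$ one obtains the Sklyanin algebras. These are finite over their centres when $\tau$ has finite order, by \cite{ATV} for $n=3$ and by Tate and Van den Bergh \cite{TV} in general. Their centres were determined for $n=3,4$ by Smith and Tate \cite{ST}; see also \cite{OF95}.

Much less is known for $1<k<n-1$. Chirvasitu, Kanda and Smith \cite{CKS2} proved that $Q_{n,k}(E,\tau)$ is Koszul, with the Hilbert series of a polynomial ring, when $\tau$ has \emph{infinite} order. As far as we know, it has not been shown for these $k$ that the algebra is finite over its centre at points of finite order.

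For $x\in\Z/n\Z$, let $\overline{x}\in\{0,\dots,n-1\}$ be its representative. We set
\begin{equation}\label{eqf}
f(0)=0,\qquad f(x)=n-\overline{x}-\overline{kx}\quad(x\neq0),\qquad M_{n,k}=\big(f(j-i)\big)_{i,j\in\Z/n\Z},
\end{equation}
and $c=\gcd(n,k+1)$. The matrix $M_{n,k}$ is skew-symmetric of rank $n-c$. Let $h_1,\dots,h_{(n-c)/2}$ be its invariant factors.

\begin{maintheorem}\label{mainB}
Let $\tau\in\Q/\Z$ have order $\ell$, and assume that $n\tau$ has order at least $3$. Then the following hold for $Q=Q_{n,k}(E,\tau)$, for all $\eta$ outside a discrete subset of $\HH$.
\begin{enumerate}
\item $Q$ is a finite module over its centre. It is a noetherian, Koszul, Auslander-regular domain and a maximal order, with Hilbert series $(1-s)^{-n}$.
\item The Hilbert series of $Z(Q)$ is $\sum s^{|\alpha|}$, summed over the $\alpha\in\N^n$ with $M_{n,k}\,\alpha\equiv0\pmod\ell$, and
$$\PI(Q)=\prod_{i=1}^{(n-c)/2}\frac{\ell}{\gcd(h_i,\ell)}.$$
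\item If $\gcd(\ell,n)=1$, then $\PI(Q)=\ell^{\frac{n-c}{2}}$. Moreover, $Z(Q)$ is a complete intersection, generated by $n$ elements of degree $\ell$ and $c$ elements of degree $n/c$, subject to $c$ relations of degree $\ell n/c$.
\end{enumerate}
\end{maintheorem}

Every pair $(E,\tau)$ with $\tau$ of order $\ell$ is isomorphic to one with $\tau=1/\ell$, and the algebra depends only on the isomorphism class of the pair \cite{CKS4}. So nothing is lost by taking $\tau\in\Q/\Z$. We expect the exceptional set to be empty, but we do not prove this. Nor do we treat the case where $n\tau$ has order $2$.

Letting $\ell$ tend to infinity, we obtain the description of the generic centre that was put forward by Feigin and Odesskii (see \cite{OF89,Ode}).

\begin{maintheorem}\label{mainC}
For all $(\eta,\tau)$ outside a countable union of proper analytic subsets of $\HH\times\C$, the centre of $Q_{n,k}(E,\tau)$ is a polynomial ring on $c$ generators of degree $n/c$.
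\end{maintheorem}

The proofs build on several earlier ideas. The bracket induced on the centre by a deformation is Hayashi's \cite{Hys}. Its higher order version was used for Sklyanin algebras by Walton, Wang and Yakimov \cite{WWY}. Artin and de Jong \cite{AdJ} used the fact that a noncommutative deformation of an order on a surface gives a bivector vanishing on the ramification locus. Our Lemma \ref{lemDer} is a quantum form of Demazure's description of toric vector fields \cite{Dem}. Part (b) of Theorem \ref{mainA} is close to \cite{Eti}. The degeneration of $Q_{n,k}(E,\tau)$ to a quantum affine space is also known, and both it and the weights of its first order terms appear in the work of Matviichuk, Pym and Schedler \cite{MPS}. What we add is that the obstruction to lifting the centre has only critical weights, and that for elliptic algebras it can be absorbed by moving $\tau$.

The paper is organised as follows. In Section \ref{sectionToric}, we define the obstruction and locate its weights. In Section \ref{sectionFiltered}, we prove Theorem \ref{mainA} and apply it to partition subalgebras and to other examples. Section \ref{sectionElliptic} describes the quantum affine space associated to an elliptic algebra, together with its matrix. Finally, Theorems \ref{mainB} and \ref{mainC} are proved in Section \ref{sectionMain}.

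\section{Quantum toric algebras and their deformations}\label{sectionToric}

\subsection{Quantum toric algebras}

We keep the notation of the introduction, so that $\Gamma=\{\alpha\in\Lambda\mid v(\alpha)\geq0\text{ for all }v\in\V\}$. Set $\Gamma_0=\Gamma\cap\Lambda_0$. Since the values of $\chi$ are roots of unity in $\K$, the index $[\Lambda:\Lambda_0]$ is finite and is invertible in $\K$. For $v\in\V$, the monoid $\Gamma\cap\ker v$ generates the group $\ker v$, and $\Gamma_0\cap\ker v$ generates $\Lambda_0\cap\ker v$. Moreover, $\Gamma$ contains an element on which $v$ takes the value $1$.

The algebra $B$ is an affine noetherian domain. Inverting its monomials gives a quantum torus $T=\bigoplus_{\alpha\in\Lambda}\K x^\alpha$. The centre $Z:=Z(B)$ is spanned by the $x^\mu$ with $\mu\in\Gamma_0$, and $B$ is a finite $Z$-module of rank $[\Lambda:\Lambda_0]$. Suppose that $\chi=q^M$, where $q$ has order $\ell$ and $M$ is an integral skew-symmetric matrix with invariant factors $h_i$. Then the skew-normal form of $M$ gives
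\begin{equation}\label{eqDP}
\PI(B)=[\Lambda:\Lambda_0]^{1/2}=\prod_i\frac{\ell}{\gcd(h_i,\ell)};
\end{equation}
see \cite{DP} and \cite[Lemma 3.1]{BLR}.

Every derivation of $B$ is a finite sum of derivations that are homogeneous for the grading by $\Lambda$. We call their degrees \emph{weights}. For $g\in\Hom(\Lambda,\K)$, let $\partial_g$ be the derivation with $\partial_g(x^\alpha)=g(\alpha)x^\alpha$.

\begin{lemma}\label{lemDer}
Let $\delta$ be a nonzero derivation of $B$ of weight $\nu$.
\begin{enumerate}[(i)]
\item If $\nu\notin\Lambda_0$, then $\nu\in\Gamma$ and $\delta$ is a scalar multiple of $\ad x^\nu$.
\item If $\nu\in\Lambda_0$, then $\delta=x^\nu\partial_g$ for some $g\in\Hom(\Lambda,\K)$. If moreover $v(\nu)<0$ for some $v\in\V$, then $v(\nu)=-1$ and $g\in\K v$.
\end{enumerate}
In particular, a derivation of $B$ that vanishes on $Z$ is inner.
\end{lemma}
\begin{proof}
Extend $\delta$ to $T$ and write $\delta(x^\alpha)=g(\alpha)x^\nu x^\alpha$. The Leibniz rule reads
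$$g(\alpha+\beta)=g(\alpha)+\chi(\alpha,\nu)g(\beta).$$
In particular, the zeros of $g$ form a subgroup of $\Lambda$. If $\nu\in\Lambda_0$, then $g$ is additive. Otherwise, exchanging $\alpha$ and $\beta$ shows that $g$ is a multiple of $1-\chi(-,\nu)$. In that case $\delta$ is a multiple of $\ad x^\nu$, and $g(\nu)=0$.

Suppose that $v(\nu)<0$. As $\delta(B)\subseteq B$, we have $g(\alpha)=0$ whenever $\alpha\in\Gamma$ and $v(\alpha)<-v(\nu)$. Hence $g$ vanishes on $\ker v$. If $v(\nu)\leq-2$, then $g$ also vanishes at an element with $v(\alpha)=1$, and so $g=0$. Therefore $v(\nu)=-1$, and $\Lambda=\ker v\oplus\Z\nu$. Since $g\neq0$, this forces $g(\nu)\neq0$. Thus $\nu\in\Lambda_0$ and $g\in\K v$. This proves (i) and (ii).

If a derivation vanishes on $Z$, then so do its homogeneous components. A component $x^\nu\partial_g$ then has $g|_{\Lambda_0}=0$. So $g=0$, because $[\Lambda:\Lambda_0]$ is invertible in $\K$. The other components are inner by (i).
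\end{proof}

\subsection{The obstruction to lifting the centre}

We treat filtered and formal deformations together.

\begin{definition}
A \emph{deformation} of $B$ is an $\N$-graded algebra $\A$ with a homogeneous central regular element $t$ such that $\A/t\A=B$, and such that one of the following holds:
\begin{itemize}
\item $\deg t=1$ (the \emph{filtered} case);
\item $\deg t=0$, and $\A$ is a $\K[[t]]$-algebra whose homogeneous components are free of finite rank (the \emph{formal} case).
\end{itemize}
An element of $\A$ is \emph{$N$-central} if it is central modulo $t^N\A$. The deformation is \emph{$N$-central} if every element of $Z$ has an $N$-central lift.
\end{definition}

The Rees algebra of a filtered algebra $A$ with $\gr A=B$ is a deformation of the first kind. Every deformation is $1$-central. The homogeneous components of an $N$-central element are again $N$-central.

Assume that $\A$ is $N$-central, and let $\tilde z$ be an $N$-central lift of $z\in Z$. Then $t^{-N}[\tilde z,-]$ is a derivation of $\A$. It induces a derivation $\delta_{\tilde z}$ of $B$, which necessarily preserves $Z$. We define the \emph{$N^{\text{th}}$ obstruction} by
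$$\pi_N(z,w):=\delta_{\tilde z}(w)\in Z\qquad(z,w\in Z).$$

\begin{lemma}\label{lemObs}
The map $\pi_N$ does not depend on the choice of lifts, and it is an alternating biderivation of $Z$. It vanishes if and only if $\A$ is $(N+1)$-central. In that case, every homogeneous $N$-central lift becomes $(N+1)$-central after adding a suitable element of $t^N\A$ of the same degree.
\end{lemma}
\begin{proof}
Let $\tilde w$ be an $N$-central lift of $w$. Then $\delta_{\tilde z}(w)$ is the image of $t^{-N}[\tilde z,\tilde w]$ in $B$, and so it equals $-\delta_{\tilde w}(z)$. This gives the first assertion, and shows that $\pi_N=0$ when $\A$ is $(N+1)$-central. Conversely, if $\pi_N=0$, then $\delta_{\tilde z}$ vanishes on $Z$. By Lemma \ref{lemDer}, $\delta_{\tilde z}=\ad b$ for some $b\in B$, which we may take to be homogeneous if $\tilde z$ is. For a homogeneous lift $\tilde b$ of $b$, the element $\tilde z-t^N\tilde b$ is $(N+1)$-central.
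\end{proof}

The biderivation $\pi_N$ extends to the centre of $T$. So there is a finite decomposition
\begin{equation}\label{eqWeights}
\pi_N(x^\mu,x^{\mu'})=\sum_{\gamma\in\Lambda_0}\pi_{N,\gamma}(\mu,\mu')\,x^\gamma x^\mu x^{\mu'},
\end{equation}
where each $\pi_{N,\gamma}$ is an alternating $\K$-valued form on $\Lambda_0$. Such a form extends uniquely to $\Lambda\otimes\K$. We call $\gamma$ a \emph{weight} of $\pi_N$ if $\pi_{N,\gamma}\neq0$.

Every weight satisfies $\deg\gamma=-N\deg t$. Suppose that $\A$ has a further grading by an abelian group $H$, in which $t$ has degree $0$ and $x^\alpha$ has degree $\wt(\alpha)$ for a homomorphism $\wt:\Lambda\to H$. Then every weight also satisfies $\wt(\gamma)=0$. Finally, $\pi_N$ is invariant under all automorphisms of $\A$ that fix $t$.

\begin{proposition}\label{propCritical}
Every weight of $\pi_N$ is critical. Moreover, if $\tilde z$ is an $N$-central lift of $x^\mu$, where $\mu\in\Gamma_0$, then for some $b\in B$ we have
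\begin{equation}\label{eqDelta}
\delta_{\tilde z}=\ad b+\sum_\gamma x^\gamma x^\mu\,\partial_{\pi_{N,\gamma}(\mu,-)}.
\end{equation}
\end{proposition}
\begin{proof}
By Lemma \ref{lemDer}, the components of $\delta_{\tilde z}$ with weight outside $\Lambda_0$ are inner. The other components are determined by their restrictions to $Z$. This gives (\ref{eqDelta}), and shows that each term of the sum is a derivation of $B$.

Let $\gamma$ be a weight, put $\pi=\pi_{N,\gamma}$, and suppose that $v(\gamma)<0$ for some $v\in\V$. For $\mu\in\Gamma_0\cap\ker v$ we have $v(\mu+\gamma)=v(\gamma)$. By Lemma \ref{lemDer}(ii), the linear form $\pi(\mu,-)$ lies in $\K v$, and it is zero unless $v(\gamma)=-1$. These elements $\mu$ span the hyperplane $v=0$ of $\Lambda\otimes\K$.

The radical of a nonzero alternating form cannot contain a hyperplane, so $v(\gamma)=-1$. Also, $\pi$ restricts to zero on this hyperplane. Hence $\pi$ has rank $2$, and $v$ belongs to the plane of linear forms $\{\pi(\alpha,-)\mid\alpha\in\Lambda\otimes\K\}$. This plane does not depend on $v$. So $\gamma$ is critical.
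\end{proof}

\begin{proposition}\label{propLift}
Assume that $\A$ is $N$-central for all $N$. Then $Z(\A)/tZ(\A)=Z$, and $\A$ is a domain which is a finite $Z(\A)$-module of rank $[\Lambda:\Lambda_0]$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{lemObs} repeatedly to a homogeneous lift of a homogeneous element of $Z$. In the filtered case the corrections are eventually zero, for degree reasons. In the formal case they converge. In both cases we obtain a central lift. As $t$ is central and regular, $Z(\A)\cap t\A=tZ(\A)$, and so $Z(\A)/tZ(\A)=Z$.

By Nakayama's lemma, $Z(\A)$ is a finitely generated algebra over $\K[t]$ or $\K[[t]]$, and $\A$ is a finite $Z(\A)$-module. The ring $\A$ is a domain because $B$ is a domain and $\bigcap_Nt^N\A=0$. The localisation of $Z(\A)$ at the prime ideal $tZ(\A)$ is a discrete valuation ring. The corresponding localisation of $\A$ is finite and torsion-free over it, hence free. Reducing modulo $t$ shows that its rank is the rank of $B$ over $Z$.
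\end{proof}

\section{PI degree of filtered deformations}\label{sectionFiltered}

\subsection{The general result}

We prove a slightly stronger form of Theorem \ref{mainA}, which takes a grading into account. Theorem \ref{mainA} is the case $H=0$.

\begin{theorem}\label{thmFiltered}
Let $A$ be an $\N$-filtered algebra with $\gr A\cong B$. Suppose that $A$ and its filtration are graded by an abelian group $H$, and that the induced grading on $B$ is given by a homomorphism $\wt:\Lambda\to H$. Assume that one of the following holds:
\begin{enumerate}[(a)]
\item no critical element $\gamma$ satisfies $\deg\gamma<0$ and $\wt(\gamma)=0$;
\item $\mathrm{char}(\K)=0$ and $A$ is a PI algebra.
\end{enumerate}
Then $\gr Z(A)=Z$, the algebra $A$ is finite over $Z(A)$, and $\PI(A)=[\Lambda:\Lambda_0]^{1/2}$.
\end{theorem}
\begin{proof}
Let $\A$ be the Rees algebra of $A$. Its centre is the Rees algebra of $Z(A)$, and $\Frac(\A)=\Frac(A)(t)$. By Lemma \ref{lemObs} and Proposition \ref{propLift}, it is enough to show that $\pi_N=0$ whenever $\A$ is $N$-central. In case (a) this follows from Proposition \ref{propCritical}.

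In case (b), the division ring $D=\Frac(A)$ is finite-dimensional over its centre. Extend the degree function from $A$ to $D$. Let $z,w\in Z$ be homogeneous. Choose lifts $a,b\in A$ of $z,w$ coming from homogeneous $N$-central elements of $\A$. The inequalities
$$\deg[a,y]\leq\deg z+\deg y-N,\qquad\deg[b,y]\leq\deg w+\deg y-N$$
hold for $y\in A$. By the Leibniz rule they hold for all $y\in D$. In particular, every conjugate of $a$ differs from $a$ by an element of degree less than $\deg z$.

By Wedderburn's theorem \cite[(16.9)]{Lam}, the minimal polynomial of $a$ over $Z(D)$ is a product of linear factors $X-a_i$, with each $a_i$ conjugate to $a$. So the average $a'$ of the $a_i$ is central, and $\deg(a-a')<\deg z$. It follows that $[a,b]=[a-a',b]$ has degree less than $\deg z+\deg w-N$. That is, $\pi_N(z,w)=0$.
\end{proof}

\subsection{Partition subalgebras and other examples}

In this subsection, $q$ is a primitive $\ell^{\text{th}}$ root of unity.

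\begin{corollary}\label{corNondeg}
Let $\chi=q^M$, where $M$ is nondegenerate, and let $h$ be the largest invariant factor of $M$. If $\ell$ does not divide $h$, then every $\N$-filtered algebra $A$ with $\gr A\cong B$ is finite over its centre, and its PI degree is given by (\ref{eqDP}).
\end{corollary}
\begin{proof}
The skew-normal form of $M$ shows that $\Lambda_0\subseteq d\Lambda$, where $d=\ell/\gcd(h,\ell)>1$. So no $v\in\V$ takes the value $-1$ on $\Lambda_0$. Hence every critical element lies in $\Gamma$ and has nonnegative degree.
\end{proof}

For instance, the invariant factors of the matrix of a diagram are powers of $2$ by \cite[Theorem 3.3]{BLR}. Suppose that the diagram has $N$ white boxes and that its matrix is nondegenerate. Then, for odd $\ell>1$, every filtered deformation of the associated quantum affine space has PI degree $\ell^{N/2}$.

For partition subalgebras, we recover the reduction step of \cite{BLR}, and we obtain the centre as well. For quantum matrices, compare \cite{JZ}.

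\begin{corollary}
Let $\ell>2$, and let $\oh_q(Y_\lambda)$ be a partition subalgebra with matrix $M_\lambda$, as in \cite{BLR}. Filter it by setting $\deg X_{i,j}=ij$. Then the centre of $\oh_q(Y_\lambda)$ has a basis whose leading terms are the monomials $X^\alpha$ with $M_\lambda\alpha\equiv0\pmod\ell$.
\end{corollary}
\begin{proof}
For $i<r$ and $j<p$ we have $ij+rp>ip+rj$. So the associated graded algebra is the quantum affine space attached to $M_\lambda$. Grade by row sums and column sums. A nonzero critical element with $\wt(\gamma)=0$ has at most two negative entries, each equal to $-1$. It must therefore be $\gamma=\pm(e_{i,p}+e_{r,j}-e_{i,j}-e_{r,p})$, with $i<r$ and $j<p$. But then $\chi(\gamma,e_{r,p})=q^{\pm2}\neq1$, so $\gamma\notin\Lambda_0$. Thus Theorem \ref{thmFiltered}(a) applies.
\end{proof}

\begin{example}
Let $B$ be generated by $x_1,x_2,x_3$ in degree $1$, with $x_{i+1}x_i=qx_ix_{i+1}$ for $i\in\Z/3\Z$, and let $\ell\geq3$. Here $\Lambda_0$ consists of the vectors whose three entries are congruent modulo $\ell$. A critical element with an entry $-1$ therefore has another entry that is at least $\ell-1$. Its degree is at least $\ell-3\geq0$.

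So every filtered deformation of $B$ has PI degree $\ell$. Its centre is generated by four elements, with leading terms $x_1^\ell,x_2^\ell,x_3^\ell$ and $x_1x_2x_3$. This applies to the Askey--Wilson algebras, where such central elements are usually constructed from Chebyshev polynomials.
\end{example}

\section{Elliptic algebras and their associated quantum affine spaces}\label{sectionElliptic}

From now on $\K=\C$. We fix coprime integers $n,k$ with $1\leq k<n-1$, and we let $k'$ be the inverse of $k$ in $\Z/n\Z$. Note that $1+k'\neq0$ and that $\gcd(n,1+k')=c$.

\subsection{Elliptic algebras}

Put $e(z)=\exp(2\pi iz)$. For $\alpha\in\Z/n\Z$, set
\begin{equation}\label{eqTheta}
\theta_\alpha(z)=\sum_{\nu\equiv\alpha\bmod n}e\Big(\nu z+\frac{\nu}{2n}+\frac{\nu(\nu-n)}{2n}\eta\Big).
\end{equation}
Up to a common nonzero factor depending only on $\eta$, these are the theta functions of \cite{CKS1}. The function $\theta_\alpha$ vanishes exactly on $-\frac{\alpha}{n}\eta+\frac1n\Z+\Z\eta$. When $n\tau\neq0$ in $E$, the algebra $Q_{n,k}(E,\tau)$ is generated by $x_i$, for $i\in\Z/n\Z$, subject to the relations
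\begin{equation}\label{eqRel}
\sum_{r\in\Z/n\Z}\frac{\theta_{j-i+(k-1)r}(0)}{\theta_{j-i-r}(-\tau)\,\theta_{kr}(\tau)}\,x_{j-r}x_{i+r}=0\qquad(i,j\in\Z/n\Z).
\end{equation}
It is graded by $\deg x_i=1$, and also by $\wt(x_i)=i\in\Z/n\Z$. The shift $x_i\mapsto x_{i+1}$ is an automorphism.

We use two results of Chirvasitu, Kanda and Smith.
\begin{enumerate}[(E1)]
\item If $\tau$ has infinite order in $E$, then $Q_{n,k}(E,\tau)$ has Hilbert series $(1-s)^{-n}$ \cite{CKS2}.
\item For some $g\geq1$, there are an ample, globally generated line bundle $\mathcal{L}$ on $E^g$ and a translation $\sigma$ of $E^g$ with the following properties \cite{CKS3}. The first coordinate of $\sigma$ is $(k+1-n)\tau$. There is a graded homomorphism from $Q_{n,k}(E,\tau)$ to the twisted homogeneous coordinate ring of $(E^g,\sigma,\mathcal{L})$ which is bijective in degree $1$.
\end{enumerate}

\begin{lemma}\label{lemTorsion}
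If $Q_{n,k}(E,\tau)$ is a PI algebra, then $\tau$ has finite order in $E$.
\end{lemma}
\begin{proof}
Let $L=\C(E^g)$. Identify $H^0(E^g,\mathcal{L})$ with a subspace $W\subseteq L$ containing $1$. By (E2), the subalgebra of $L[y;\sigma]$ generated by $Wy$ is a PI domain. Its division ring of fractions contains $y$ and $W$. It therefore contains $L'[y;\sigma]$, where $L'$ is the subfield generated by all the $\sigma^i(W)$. So $\sigma$ has finite order on $L'$. The extension $L/L'$ is finite, because $\mathcal{L}$ is ample and globally generated. Hence $\sigma$ has finite order, and so does $(k+1-n)\tau$.
\end{proof}

\begin{remark}\label{remGeneral}
We shall pass between formal and complex parameters as follows. Let the coefficients in (\ref{eqRel}) vary holomorphically over a connected complex manifold. They generate a countable domain $R$. Let $F=\Frac(R)$, and let $Q_F$ be the $F$-algebra defined by (\ref{eqRel}). At a point outside a countable union of proper analytic subsets, evaluation embeds $R$ in $\C$. The elliptic algebra at such a point is then $Q_F\otimes_F\C$.

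Expanding the coefficients as power series also gives an embedding of $F$ into a larger field. Multilinear identities, Hilbert series, minimal resolutions and the formation of the centre are all unaffected by extension of the base field.
\end{remark}

\subsection{The degeneration}

Fix $\tau_0\in\C$ such that $q:=e(\tau_0)$ satisfies $q^n\neq1$. We use the coordinates
$$t=e(\eta/n),\qquad u=2\pi i(\tau-\tau_0),$$
so that $e(\tau)=qe^u$. Let $\oh=\C\{u,t\}$ be the ring of convergent power series. Recall the function $f$ from (\ref{eqf}).

\begin{proposition}\label{propDeg}
The coefficients in (\ref{eqRel}) belong to $\oh$. Let $\QQ$ be the graded $\oh$-algebra that they define.
\begin{enumerate}[(i)]
\item The ordered monomials in $x_0,\dots,x_{n-1}$ form an $\oh$-basis of $\QQ$. The quotient $\QQ/t\QQ$ is the quantum affine space over $\C\{u\}$ with relations
$$x_jx_i=(qe^u)^{f(j-i)}x_ix_j.$$
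\item There is a relation $x_{1+k'}x_0-\rho\,x_0x_{1+k'}=ty$ in $\QQ$, where $\rho\in\oh$ and $y\in\QQ_2$. The monomial $x_1x_{k'}$ occurs with nonzero coefficient in the reduction of $y$ modulo $(u,t)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $w(\alpha)=\alpha(\alpha-n)/2$. By (\ref{eqTheta}),
$$\theta_0(z)=1-e(nz)+O(t),\qquad\theta_\alpha(z)=t^{w(\alpha)}\Big(e\big(\alpha z+\tfrac{\alpha}{2n}\big)+O(t)\Big)\quad(0<\alpha<n),$$
where the error terms are convergent series in integral powers of $t$. Let $a=j-i$, $b=\overline{a-r}$ and $b'=\overline{kr}$. The coefficient of index $r$ in (\ref{eqRel}) is $\theta_{b+b'}(0)/\theta_b(-\tau)\theta_{b'}(\tau)$. It is zero if $n$ divides $b+b'$. Otherwise it is a unit of $\oh$ multiplied by
\begin{equation}\label{eqOrder}
t^{bb'}\quad\text{if }b+b'<n,\qquad\qquad t^{(n-b)(n-b')}\quad\text{if }b+b'>n.
\end{equation}
So the relations with $a=0$ vanish modulo $t$. When $a\neq0$, only the terms $r=0$ and $r=a$ survive modulo $t$. With $\epsilon=qe^u$, they give
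$$\frac{\epsilon^{\overline a}}{1-\epsilon^n}\,x_jx_i+\frac{\epsilon^{-\overline{ka}}}{1-\epsilon^{-n}}\,x_ix_j=0,$$
that is, $x_jx_i=\epsilon^{f(a)}x_ix_j$.

By Nakayama's lemma, the ordered monomials of degree $d$ span $\QQ_d$. The rank of $\QQ_d$ over $\oh$ is the dimension of the degree $d$ component of $Q_{n,k}(E,\tau)$ at a general nearby point. By (E1), this is the number of ordered monomials. So they form a basis, which proves (i).

For (ii), take $i=0$ and $j=a=1+k'$, and divide the relation by the coefficient of $x_jx_i$. By (\ref{eqOrder}), a term has order exactly $1$ in $t$ only when $b=b'=1$ or $b=b'=n-1$. The first case occurs for $r=k'$, and gives the monomial $x_1x_{k'}$. The second can occur only for $r=-k'$, and gives the monomial $x_{1+2k'}x_{-k'}$. These two monomials are not proportional, because $-k'\notin\{1,k'\}$.
\end{proof}

We call $B:=\QQ/(u,t)$ the quantum affine space \emph{associated} to the elliptic algebra. Its matrix is $M:=M_{n,k}$, and its lattice is $\Lambda=\Z^n$, with basis $(e_i)_{i\in\Z/n\Z}$.

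\subsection{Properties of the matrix $M_{n,k}$}

For a function $\psi$ on $\Z/n\Z$, write $(\Delta_r\psi)(x)=\psi(x+r)-\psi(x)$. Let $\mathbf{1}_a$ be the characteristic function of $\{a\}$. Define $\varphi(0)=0$, and $\varphi(x)=\overline{x}/n-1/2$ for $x\neq0$. Then
\begin{equation}\label{eqSaw}
f(x)=-n\big(\varphi(x)+\varphi(kx)\big).
\end{equation}

\begin{lemma}\label{lemMatrix}
\
\begin{enumerate}[(i)]
\item $\Delta_1\Delta_{k'}f=n(\mathbf{1}_{-1-k'}-\mathbf{1}_0)$.
\item Over any field whose characteristic does not divide $n$, the kernel of $M$ consists of the vectors that are constant on residue classes modulo $c$. Thus $M$ has rank $n-c$, and every prime factor of an invariant factor of $M$ divides $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $\Delta_1\varphi=\frac1n-\frac12(\mathbf{1}_0+\mathbf{1}_{-1})$. Similarly, applying $\Delta_{k'}$ to $x\mapsto\varphi(kx)$ gives $\frac1n-\frac12(\mathbf{1}_0+\mathbf{1}_{-k'})$. Apply $\Delta_{k'}$ to the first identity and $\Delta_1$ to the second. The sum of the results is $\mathbf{1}_0-\mathbf{1}_{-1-k'}$. Now use (\ref{eqSaw}).

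(ii) We may assume that the field is algebraically closed. The matrix $M$ is circulant. So the vectors $(\omega^j)_j$, with $\omega^n=1$, form a basis of eigenvectors, with eigenvalues $\hat f(\omega)=\sum_xf(x)\omega^x$. We have $\hat f(1)=0$, as $f$ is an odd integer-valued function. By (i),
$$(\omega^{-1}-1)(\omega^{-k'}-1)\hat f(\omega)=n(\omega^{-1-k'}-1).$$
Hence $\hat f(\omega)=0$ exactly when $\omega^c=1$, which gives the kernel. The rank of $M$ is therefore the same over $\Q$ as modulo any prime not dividing $n$.
\end{proof}

\begin{lemma}\label{lemNoCritical}
Assume that $q$ is a root of unity and that $q^n$ has order at least $3$. Then the only critical element $\gamma$ for $B$ with $\deg\gamma=0$ and $\wt(\gamma)=0$ is $\gamma=0$.
\end{lemma}
\begin{proof}
Suppose that $\gamma\neq0$. It has at most two negative entries, each equal to $-1$, and its entries sum to zero. We cannot have $\gamma=e_a-e_i$, since $\wt(\gamma)=0$. So
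$$\gamma=e_{i+r}+e_{i+p}-e_i-e_{i+r+p}$$
for some nonzero $r,p\in\Z/n\Z$ with $r+p\neq0$.

The entries of $M\gamma$ are values of $-\Delta_r\Delta_pf$. They are divisible by $n$, because $f(x)\equiv-(1+k)x\pmod n$. For every $r$, the values of $\Delta_r\varphi$ lie in an interval of length $1$. So $|\Delta_r\Delta_p\varphi|\leq1$ for all $r$ and $p$. By (\ref{eqSaw}), the entries of $M\gamma$ therefore lie in $\{0,\pm n,\pm2n\}$. Since $\gamma\in\Lambda_0$ and $q^n$ has order at least $3$, we conclude that $M\gamma=0$.

By Lemma \ref{lemMatrix}(ii), $\gamma$ is constant on residue classes modulo $c$, and these classes have $n/c\geq2$ elements. As $\gamma$ has exactly two negative entries, we get $n=2c$ and $r+p=c$. The positive entries form a single class as well, so $r-p=c$. Thus $2r=0$ in $\Z/n\Z$, which gives $r=c$ and $p=0$. This is a contradiction.
\end{proof}

\section{PI degree and centre of elliptic algebras}\label{sectionMain}

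Until Subsection \ref{subsecGeneric}, we take $\tau_0\in\Q$. We let $\ell$ be the order of $q=e(\tau_0)$, and we assume that $q^n$ has order at least $3$.

For $\upsilon\in t\C[[t]]$, let $\QQ(\upsilon)$ be the $\C[[t]]$-algebra obtained from $\QQ$ by the substitution $u=\upsilon$. By Proposition \ref{propDeg}, it is a formal deformation of $B$. We want to show that $\QQ(0)$ is $N$-central for all $N$. We first prove this for $\QQ(\upsilon)$ with a suitable $\upsilon$, and then show that $\upsilon=0$.

\subsection{The obstruction for elliptic algebras}

\begin{proposition}\label{propDirection}
Assume that $\QQ(\upsilon)$ is $N$-central. Then there is a scalar $\lambda\in\C$ such that
$$\pi_N(x^\mu,x^{\mu'})=\lambda\,(\mu^TM\mu')\,x^\mu x^{\mu'}\qquad(\mu,\mu'\in\Gamma_0).$$
\end{proposition}
\begin{proof}
By Proposition \ref{propCritical} and Lemma \ref{lemNoCritical}, the only possible weight of $\pi_N$ is $0$. Put $\pi=\pi_{N,0}$. Since the shift is an automorphism of $\QQ(\upsilon)$, we have $\pi(e_i,e_j)=p(j-i)$ for an odd function $p:\Z/n\Z\to\C$.

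Set $j=1+k'$, and fix an index $m\notin\{0,j\}$. The element $x_m^\ell$ is central in $B$. Choose an $N$-central lift $\tilde z$ of it, and subtract a suitable inner derivation from $t^{-N}[\tilde z,-]$. By (\ref{eqDelta}), we obtain a $\C[[t]]$-linear derivation $D$ of $\QQ(\upsilon)$ with
$$D(x_a)\equiv\xi_a\,z\,x_a\pmod t\qquad\text{for all }a,$$
where $z=x_m^\ell\in\QQ(\upsilon)$ and $\xi_a=\ell\,p(a-m)$.

Apply $D$ to the relation $x_jx_0-\rho\,x_0x_j=ty$ of Proposition \ref{propDeg}(ii). Let $J$ be the ideal generated by $x_0$, $x_j$ and $t$. Since $z$ is central modulo $t$, we have
$$D(x_jx_0)\equiv(\xi_0+\xi_j)\,z\,x_jx_0,\qquad D(x_0x_j)\equiv(\xi_0+\xi_j)\,z\,x_0x_j\pmod{tJ}.$$
Hence $tD(y)\equiv(\xi_0+\xi_j)\,z\,ty\pmod{tJ}$. As $t$ is regular, it follows that
$$D(y)\equiv(\xi_0+\xi_j)\,zy\pmod J.$$

The quotient by $J$ is the quantum affine space on the variables other than $x_0$ and $x_j$. None of $m$, $1$ and $k'$ lies in $\{0,j\}$, so $x_m^\ell x_1x_{k'}$ is a nonzero monomial of this quotient. Comparing its coefficients gives $\xi_1+\xi_{k'}=\xi_0+\xi_{1+k'}$. In other words, $(\Delta_1\Delta_{k'}p)(-m)=0$.

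Thus $\Delta_1\Delta_{k'}p$ is supported on $\{0,-1-k'\}$. Its values sum to zero. By Lemma \ref{lemMatrix}(i), there is $\lambda\in\C$ with $\Delta_1\Delta_{k'}(p-\lambda f)=0$. Both $1$ and $k'$ generate $\Z/n\Z$, so $p-\lambda f$ is constant. Being odd, it is zero.
\end{proof}

\subsection{Removing the obstruction}

\begin{lemma}\label{lemMove}
There exists $\upsilon\in t\C[[t]]$ such that $\QQ(\upsilon)$ is $N$-central for all $N$.
\end{lemma}
\begin{proof}
Use the monomial basis to identify all the algebras $\QQ(\upsilon)$ as $\C[[t]]$-modules. Suppose that $\QQ(\upsilon_N)$ is $N$-central; we may start with $\upsilon_1=0$. Let $\lambda$ be as in Proposition \ref{propDirection}, and put $\upsilon_{N+1}=\upsilon_N+\lambda t^N$. The products of $\QQ(\upsilon_N)$ and $\QQ(\upsilon_{N+1})$ agree modulo $t^N$. So the two algebras have the same $N$-central elements.

Modulo $t^{N+1}$, the two products differ by $\lambda t^N$ times the derivative with respect to $u$ of the product of $\QQ$, taken at $u=t=0$. This derivative can be computed in $\QQ/t\QQ$. There, for $\mu,\mu'\in\Gamma_0$, Proposition \ref{propDeg}(i) gives
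$$[x^\mu,x^{\mu'}]=\big(1-e^{u\,\mu^TM\mu'}\big)\,x^\mu x^{\mu'}.$$
So passing from $\upsilon_N$ to $\upsilon_{N+1}$ adds $-\lambda(\mu^TM\mu')x^\mu x^{\mu'}$ to $\pi_N(x^\mu,x^{\mu'})$. The new obstruction is zero, and $\QQ(\upsilon_{N+1})$ is $(N+1)$-central by Lemma \ref{lemObs}.

Let $\upsilon=\lim\upsilon_N$. Then $\QQ(\upsilon)$ agrees with $\QQ(\upsilon_N)$ modulo $t^N$, so it is $N$-central for every $N$.
\end{proof}

\begin{proposition}\label{propCentral}
The deformation $\QQ(0)$ is $N$-central for all $N$.
\end{proposition}
\begin{proof}
Take $\upsilon$ as in Lemma \ref{lemMove}, and suppose that $\upsilon\neq0$. By Proposition \ref{propLift}, $\QQ(\upsilon)$ is finite over its centre. So it satisfies some standard identity $S$. Evaluate $S$ on all tuples of monomials of $\QQ$, and let $I\subseteq\oh$ be the ideal generated by the coordinates of these values in the monomial basis. Every element of $I$ vanishes under the substitution $u=\upsilon$.

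If $I\neq0$, then $\upsilon$ is a formal root of a nonzero convergent series. It is then convergent, by the Weierstrass preparation theorem and the convergence of Puiseux expansions. If $I=0$, we replace $\upsilon$ by $t$. In either case, we have a nonzero convergent series $\upsilon$, with $\upsilon(0)=0$, such that $\QQ(\upsilon)$ satisfies $S$.

Consider the function $\tau(\eta)=\tau_0+\upsilon(e(\eta/n))/2\pi i$, which is holomorphic when $\mathrm{Im}\,\eta$ is large. By Remark \ref{remGeneral}, the algebra $Q_{n,k}(E,\tau(\eta))$ satisfies $S$ for all but countably many such $\eta$. By Lemma \ref{lemTorsion}, $\tau(\eta)\in\Q+\Q\eta$ for these $\eta$. So, for some $a,b\in\Q$, the holomorphic function $\tau(\eta)-a-b\eta$ has uncountably many zeros, and it vanishes identically. As $\tau(\eta+n)=\tau(\eta)$, we get $b=0$. Then $\upsilon$ is constant, which is a contradiction.
\end{proof}

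\subsection{PI degree of elliptic algebras}

\begin{proof}[Proof of Theorem \ref{mainB}]
Take $\tau=\tau_0$, and let $\A=\QQ(0)$.

\textbf{Step 1: the algebra $\A[t^{-1}]$.} By Propositions \ref{propLift} and \ref{propCentral}, $\A$ is finite over its centre, and $Z(\A)/tZ(\A)=Z(B)$. The homogeneous components of $\A$ and of $Z(\A)$ are free over $\C[[t]]$. So $\A[t^{-1}]$ and its centre have the Hilbert series of $B$ and of $Z(B)$, which are the series in the statement.

The algebra $B$ is Koszul of global dimension $n$. In each internal degree, the bar complex of $\A$ is a finite complex of free $\C[[t]]$-modules of finite rank, and it reduces to the bar complex of $B$. By semicontinuity of homology, the trivial module of $\A[t^{-1}]$ has a linear free resolution of length at most $n$.

Suppose now that $\gcd(\ell,n)=1$. By Lemma \ref{lemMatrix}(ii), the $h_i$ are coprime to $\ell$, and so $\Lambda_0=\ker M+\ell\Z^n$. Let $\kappa_1,\dots,\kappa_c\in\N^n$ be the characteristic vectors of the residue classes modulo $c$. Every element of $\Gamma_0$ is uniquely of the form $\sum_jr_j\kappa_j+\ell\beta$, with $0\leq r_j<\ell$ and $\beta\in\N^n$.

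Hence $Z(B)$ is generated by the $x_i^\ell$ and the $x^{\kappa_j}$. It has $c$ defining relations, which express $(x^{\kappa_j})^\ell$ as a scalar multiple of a product of the $x_i^\ell$. By flatness and Nakayama's lemma, these generators and relations lift to a presentation of $Z(\A)$.

\textbf{Step 2: specialisation.} The coefficients in (\ref{eqRel}) are holomorphic functions of $\eta\in\HH$. Let $R$ be the $\Q$-algebra that they generate, $F$ its field of fractions, and $Q_R$ the $R$-algebra defined by (\ref{eqRel}). Since $\A[t^{-1}]=Q_F\otimes_F\C((t))$, the conclusions of Step 1 hold for $Q_F$.

Choose homogeneous generators of $Z(Q_F)$, and generators of $Q_F$ as a module over $Z(Q_F)$. After inverting a nonzero element of $R$, the former generate a central $R$-subalgebra $Z_R$ of $Q_R$, over which $Q_R$ is finite. Consider the following complexes:
\begin{itemize}
\item the sequence $0\to Z_R\to Q_R\to Q_R^{\,n}$, whose last map is $z\mapsto([z,x_i])_i$;
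\item the finite free resolution of the trivial module;
\item when $\gcd(\ell,n)=1$, the presentation of the centre.
\end{itemize}
After a further localisation of $R$, these are defined over $R$. Each is a complex of finitely generated modules over a finitely generated commutative $R$-algebra, and it becomes exact over $F$. By generic freeness, after inverting one more element, they are exact, and their terms and cokernels are flat over $R$. They then remain exact under every specialisation.

In all, we have inverted a single nonzero holomorphic function on $\HH$, and its zeros form a discrete set. For every other $\eta$, the algebra $Q=Q_{n,k}(E,\tau)$ is Koszul of finite global dimension and is finite over its affine centre. The Hilbert series of $Q$ and of $Z(Q)$ are as stated, and so is the presentation of $Z(Q)$ in part 3.

\textbf{Step 3: conclusion.} By a theorem of Stafford and Zhang \cite{SZ}, a connected graded noetherian PI algebra of finite global dimension is an Auslander-regular domain and a maximal order. This proves part 1. The rank of $Q$ over $Z(Q)$ is the value at $s=1$ of the ratio of their Hilbert series. It therefore equals the rank of $B$ over $Z(B)$, and (\ref{eqDP}) gives the PI degree in part 2. If $\gcd(\ell,n)=1$, then every factor of the product equals $\ell$, by Lemma \ref{lemMatrix}(ii).
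\end{proof}

\begin{example}
For $(n,k)=(3,1)$ and $(4,1)$ we have $c=1$ and $c=2$ respectively. Part 3 of Theorem \ref{mainB} then gives PI degree $\ell$, and a centre with four and six generators respectively. This agrees with \cite{ST}.

The first algebra that is not a Sklyanin algebra is $Q_{5,2}(E,\tau)$, for which $c=1$. Let $\ell\geq3$ be coprime to $5$, and let $E$ be as in the theorem. Then the PI degree is $\ell^2$. The centre is a hypersurface, with five generators of degree $\ell$, one generator of degree $5$, and one relation of degree $5\ell$.
\end{example}

\subsection{The generic centre}\label{subsecGeneric}

We end by using points of large finite order to find the centre for very general parameters.

\begin{proof}[Proof of Theorem \ref{mainC}]
Take $\tau_0$ real and irrational in Proposition \ref{propDeg}. Then $q$ is not a root of unity, and $Z(B)$ is spanned by the $x^\alpha$ with $\alpha\in\N^n\cap\ker M$. By Lemma \ref{lemMatrix}(ii), it is the polynomial ring on $x^{\kappa_1},\dots,x^{\kappa_c}$, where the $\kappa_j$ are as above.

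Fix a degree $d$, and consider the map
$$\QQ_d\longrightarrow\QQ_{d+1}^{\,n},\qquad z\longmapsto([z,x_i])_i.$$
In the monomial bases, it is given by a matrix $P$ of functions that are holomorphic on a polydisc about $(u,t)=(0,0)$. Let $r$ be the rank of $P(0,0)$. The kernel of $P(0,0)$ is $Z(B)_d$.

Let $\tau_1$ be a rational number close to $\tau_0$ whose denominator is a prime $\ell>\max(n,d)$. An element $\alpha\in\N^n$ of degree $d$ satisfies $M\alpha\equiv0\pmod\ell$ only if $M\alpha=0$, by the description of $\Gamma_0$ in Step 1 above. Apply Propositions \ref{propLift} and \ref{propCentral} at $\tau_1$. They show that $P$ has generic rank $r$ along the line $\tau=\tau_1$. So every minor of $P$ of size $r+1$ vanishes on this line. These lines accumulate at $u=0$, and hence these minors vanish identically.

Thus $P$ has constant rank near the origin. Its kernel $Z(\QQ)_d$ is therefore a direct summand of $\QQ_d$ which reduces to $Z(B)_d$. This holds for every $d$. So $Z(\QQ)$ is free over $\oh$, and its reduction modulo $(u,t)$ is $Z(B)$. By Nakayama's lemma, $Z(\QQ)$ is a polynomial ring over $\oh$ on $c$ generators of degree $n/c$. The theorem now follows from Remark \ref{remGeneral}, applied to the complement in $\HH\times\C$ of the divisor on which $n\tau=0$ in $E$.
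\end{proof}

\end{document}
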